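\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\M{\mathcal{M}}\def\E{\mathcal{E}}\def\I{\mathcal{I}}
\def\Z{\mathcal{Z}}\def\R{\mathcal{R}}\def\m{\mathfrak{m}}
\def\Tr{\operatorname{Tr}}\def\re{\operatorname{Re}}
\begin{document}
\title[Generic planar domains]{Heat trace and heat content determine a generic smooth planar domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\Omega$ be a bounded simply connected planar domain with smooth boundary. We show that if $\Omega$ lies outside a set of first category in the $C^\infty$ topology, then every smooth planar domain with the same Dirichlet spectrum is congruent to $\Omega$. Neither domain is assumed to be convex, symmetric or analytic. The same conclusion holds for the Dirichlet heat content and, among simply connected domains, for the heat content of $\Omega$ in the plane.
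\end{abstract}
\maketitle

\section{Introduction}

The way in which a body cools depends on its shape, and much of spectral geometry is an attempt to reverse this dependence. The heat trace and the heat content are the two classical tools. Their small time expansions are known in many settings. See \cite{G} for boundary value problems, and \cite{BG15,BG14} for heat flowing out of a subdomain with smooth or singular data. The coefficients are integrals of local invariants, and behind their computation lies the question of whether the shape itself can be recovered. For the heat trace this is the question of Kac \cite{K}. The answer is negative for polygons \cite{GWW}. We show here that it is positive, for the heat trace and for the heat content, for a generic smooth simply connected domain in the plane.

By a \emph{domain} we mean a bounded connected open set $\Omega\subset\mathbb{R}^2=\mathbb{C}$ with $C^\infty$ boundary. Let $\lambda_j$ be its Dirichlet eigenvalues and let $\phi_j$ be real orthonormal eigenfunctions. The heat trace, the Dirichlet heat content, and the heat content of $\Omega$ in $\mathbb{R}^2$ are
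\begin{gather*}
Z_\Omega(t):=\sum_je^{-t\lambda_j},\qquad
Q_\Omega(t):=\sum_je^{-t\lambda_j}\Big(\int_\Omega\phi_j\Big)^2,\\
\beta_\Omega(t):=\frac1{4\pi t}\int_\Omega\int_\Omega e^{-|x-\tilde x|^2/(4t)}dxd\tilde x\,.
\end{gather*}

\subsection{The space of simply connected domains}
Each of these functions determines the perimeter, which we normalize to be $2\pi$. Let $S^1=\mathbb{R}/2\pi\mathbb{Z}$. For real $\kappa\in C^\infty(S^1)$ put $\vartheta(s)=\int_0^s\kappa$ and $\gamma(s)=\int_0^se^{i\vartheta}$. Let $\M$ be the set of those $\kappa$ for which $\vartheta(2\pi)=2\pi$, $\gamma(2\pi)=0$, and $\gamma$ embeds $S^1$. Then $\gamma$ bounds a domain $\Omega_\kappa$, with curvature $\kappa$ and outward normal $\nu=-i\gamma'$. If $\tilde\kappa(s)=\kappa(s_0\pm s)$, then $\Omega_{\tilde\kappa}$ is congruent to $\Omega_\kappa$.

The set $\M$ is relatively open in a closed subset of $C^\infty(S^1)$, so it is a Baire space. A property holds for \emph{generic} $\kappa$ if it holds on a countable intersection of dense open subsets of $\M$. The space of positively oriented smooth embeddings of $S^1$ is the product of $\M$ with groups of similarities and of reparametrizations, so this is the usual notion of genericity.

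\subsection{Determination by the heat trace}
Our main result is as follows.

\begin{theorem}\label{T1.1}
For generic $\kappa\in\M$, every domain with the same Dirichlet spectrum as $\Omega_\kappa$ is congruent to $\Omega_\kappa$.
\end{theorem}

In particular, every simply connected domain is a $C^\infty$ limit of domains which are determined by their spectrum among all smooth planar domains.

\subsection{Determination by the heat content}

\begin{theorem}\label{T1.2}
The following hold for generic $\kappa\in\M$.
\begin{enumerate}
\item Every simply connected domain $\Omega$ with $\beta_\Omega=\beta_{\Omega_\kappa}$ is congruent to $\Omega_\kappa$.
\item Every domain $\Omega$ with $Q_\Omega=Q_{\Omega_\kappa}$ is congruent to $\Omega_\kappa$.
\end{enumerate}
\end{theorem}

To know $\beta_\Omega$ is to know the distribution of $|x-\tilde x|$ on $\Omega\times\Omega$. For convex $\Omega$ this is equivalent to the chord length distribution. Assertion~(1) therefore gives a positive answer, generically in the smooth category, to Blaschke's question of whether that distribution determines a convex domain.

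\begin{remark}\rm
The proofs use Baire's theorem and exhibit no particular domain. They say nothing about real analytic boundaries, which form a set of first category, and they do not exclude isospectral smooth pairs. They use the functions $Z$, $Q$, $\beta$ themselves and not merely their asymptotic series.
\end{remark}

\subsection{Previous results}
The disc is determined by its spectrum \cite{K}. So are certain ovals \cite{Wt} and, by a theorem of Hezari and Zelditch \cite{HZ}, the ellipses of small eccentricity. Zelditch \cite{Z} proved determination within a generic class of analytic domains with a reflection symmetry. De Simoi, Kaloshin and Wei \cite{DKW} proved rigidity under deformations for symmetric domains near the disc. Melrose \cite{M} and Osgood, Phillips and Sarnak \cite{OPS} showed that isospectral sets are compact. Wolpert \cite{Wo} proved generic determination for hyperbolic surfaces, where the moduli space has finite dimension. To our knowledge, determination has not previously been shown on a dense subset of any open subset of $\M$.

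The heat content determines triangles \cite{MM}; see \cite{BDK,EGW} for other inverse problems concerning it. Blaschke's question has a negative answer for some polygons \cite{MC} and a positive one for generic polygons \cite{Wk}.

We need two known facts. Give $\kappa^{(i)}$ \emph{weight} $i+1$. A \emph{family of invariants} is a sequence $\I_j(\kappa)=\int_{S^1}P_j\,ds$, $j\ge2$, where $P_j$ is a polynomial in $\kappa,\kappa',\dots$ which is homogeneous of weight $2j+2$, has only monomials of even degree, and has quadratic part $(\kappa^{(j)})^2$.

\begin{theorem}\label{T1.4}
Let $\Omega$ have perimeter $L$ and Euler characteristic $\chi$.
\begin{enumerate}
\item \cite{MS,BL} As $t\downarrow0$,
$$Z_\Omega(t)=\frac{|\Omega|}{4\pi t}-\frac{L}{8\sqrt{\pi t}}+\frac\chi6+o(1),\qquad
Q_\Omega(t)=|\Omega|-2L\sqrt{\frac t\pi}+\pi\chi t+o(t)\,.$$
\item \cite{M,OPS} There is a family of invariants such that the coefficient of $t^{j+1/2}$ in the asymptotic series of $Z_{\Omega_\kappa}$ is a non-zero universal multiple of $\I_j(\kappa)$.
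\end{enumerate}
\end{theorem}

\subsection{Outline of the paper}
By a category argument, if a generic domain has an isospectral partner, then each small perturbation of the domain has a partner close to the first one. We perturb the curvature by a small oscillation of high frequency $N$. Section~\ref{S2} shows that the heat invariants force the partner to oscillate at the same frequency.

In Section~\ref{S3} we use such perturbations twice. The first shows that the two domains have the same distribution of $\kappa^2$. The second treats this distribution as a new invariant. It shows that $|(\kappa^2)'|$ takes the same values on each level set, and this determines the curve.

The first step needs one analytic fact: the data detect the moments of the curvature, weighted by the intensity of the oscillation. We prove this for $\beta$ in Section~\ref{S4} and for $Z$ in Section~\ref{S5}. Section~\ref{S6} treats $Q$.

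Several ingredients are adapted from elsewhere. The category argument is that of Fort \cite{F}; for a use of category in convex tomography see \cite{GSW}. Boundary layer expansions at a damped complex frequency go back to Balian and Bloch \cite{BB} and are central to \cite{Z}. Parametrices for the Dirichlet-to-Neumann map near glancing appear in \cite{V}. The variational formulae are those of Hadamard and of Garabedian and Schiffer \cite{GS}. The dilation argument of Lemma~\ref{L5.2} is in the spirit of Ivrii \cite{I}.

\section{Rapid oscillations of the curvature}\label{S2}

Let $\|\cdot\|$ be the norm of $L^2(S^1)$ and let $D=-i\partial_s$. In identities between functions on $S^1$, error terms are measured in this norm. Throughout, $N$ is a large integer and constants are independent of $N$.

Let $\M_n$ be the set of $\kappa\in\M$ with $\|\kappa\|_{C^1}\le n$ and with the chord-arc bound $|\gamma(s)-\gamma(\tilde s)|\ge\operatorname{dist}(s,\tilde s)/n$. These sets are closed in $C^\infty(S^1)$, and they increase to $\M$.

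\subsection{Admissible sequences}
Fix an even integer $k\ge4$ and put $\epsilon=N^{-k}$. Given a sequence $\kappa_N$, set
$$u_N:=N^{-2}D^{k+2}\kappa_N,\qquad \E(\kappa_N):=N^2\|(1-D^2/N^2)u_N\|^2\,.$$
The sequence is \emph{admissible of order $k$} if it lies in some $\M_n$, if $\E(\kappa_N)$ is bounded, and if
\begin{equation}\label{E2.a}
\|\kappa_N^{(j)}\|\le C_j(1+N^{j-k})\quad\text{for all }j\,.
\end{equation}
We often drop the index $N$. Define the \emph{envelope} $\Psi$, the oscillation $f$, and the \emph{moments} $\m_p$ by
$$\Psi:=2\sum_{|m|<N/2}\hat u(N+m)e^{ims},\quad f:=\re(\Psi e^{iNs}),\quad
\m_p(\kappa_N):=\int_{S^1}\kappa_N^p|\Psi|^2ds\,.$$
For an admissible sequence, Parseval's identity gives
\begin{equation}\label{E2.b}
\|\Psi\|\le C,\qquad\|\Psi'\|^2\le C\E(\kappa_N),\qquad u=f+O(N^{-1})\,.
\end{equation}

\begin{lemma}\label{L2.1}
Fix a family of invariants.
\begin{enumerate}
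\item A subset of $\M_n$ on which each $\I_j$ is bounded is bounded in $C^\infty$.
\item Let $\kappa_N$ be admissible, and let $\tilde\kappa_N\in\M_n$ satisfy $\I_j(\tilde\kappa_N)=\I_j(\kappa_N)$ for all $j$. Then $\tilde\kappa_N$ is admissible of the same order.
\item If in addition $\m_2(\kappa_N)-\m_2(\tilde\kappa_N)\to0$, then $\E(\kappa_N)-\E(\tilde\kappa_N)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the highest derivative in a monomial occurs only once, an integration by parts lowers it. Hence
$$\I_j(\kappa)=\|\kappa^{(j)}\|^2+a_j\|\kappa\kappa^{(j-1)}\|^2+\mathcal{J}_j(\kappa),$$
where $a_j$ is a constant and $\mathcal{J}_j$ is a linear combination of integrals $\int\kappa^{(n_1)}\cdots\kappa^{(n_e)}$ with
$$e\ge4,\qquad j-2\ge n_1=n_2\ge\dots\ge n_e,\qquad n_1+\dots+n_e\le2j-2\,.$$

Suppose that (\ref{E2.a}) holds for derivatives of order less than $j$. We have $\|g\|_\infty^2\le C\|g\|\,\|g\|_{H^1}$. So for $i\le j-2$, the norm $\|\kappa^{(i)}\|_\infty$ is $O(1)$ if $i<k$ and is $O(N^{i-k+1/2})$ if $i\ge k$. Estimate the first two factors of a monomial in $L^2$ and the others in $L^\infty$. If $n_3<k$, the result is $O(1+N^{2(j-2-k)})$. If $n_3\ge k$, the exponent of $N$ is at most $2j-2-3k+\frac12$. Thus
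\begin{equation}\label{E2.c}
\mathcal{J}_j=O(1+N^{2(j-k)-3}),\qquad\|\kappa\kappa^{(j-1)}\|^2=O(1+N^{2(j-k)-2})\,.
\end{equation}
So (\ref{E2.a}) for the order $j$ is equivalent to $\I_j=O(1+N^{2(j-k)})$. Induction on $j\ge2$ gives (\ref{E2.a}) for $\tilde\kappa_N$. The same induction with $N$ replaced by $1$ gives Assertion~(1).

By (\ref{E2.c}), both sequences satisfy
\begin{gather*}
N^{-2}\I_{k+2}-2N^{-4}\I_{k+3}+N^{-6}\I_{k+4}=\E+\mathcal{F}+O(N^{-1}),\quad\text{where}\\
\mathcal{F}:=a_{k+2}\|\kappa(D/N)^{-1}u\|^2-2a_{k+3}\|\kappa u\|^2+a_{k+4}\|\kappa(D/N)u\|^2\,.
\end{gather*}
By (\ref{E2.a}), $\mathcal{F}$ is bounded. Hence $\E(\tilde\kappa_N)$ is bounded, which proves Assertion~(2).

Let $0<\delta<\frac12$. The Fourier modes $|m|<\delta N$ of $(D/N)^{\pm1}u$ have norm $O(\delta)$, since $\|\kappa^{(k)}\|$ is bounded. On the other modes,
$$|(m/N)^{\pm1}-\operatorname{sgn}m|\le C\delta^{-1}|1-m^2/N^2|\,.$$
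Therefore $(D/N)^{\pm1}u=i\operatorname{Im}(\Psi e^{iNs})+o(1)$. Since $\Psi$ is bounded in $H^1$, we have $\int\kappa^2\Psi^2e^{2iNs}ds=O(N^{-1})$. Consequently
$$\mathcal{F}=\tfrac12(a_{k+2}-2a_{k+3}+a_{k+4})\m_2+o(1),$$
and Assertion~(3) follows.
\end{proof}

\subsection{The slow part and the oscillating part}
Put $\eta=1/(4k+16)$ and $M=N^{1-\eta}$. For a function $g$ on $S^1$ write $g=g^\flat+g^\sharp$, where $g^\flat$ is the sum of the Fourier modes with $|m|\le M$.

\begin{lemma}\label{L2.2}
Let $\kappa=\kappa_N$ be admissible, with curve $\gamma$ and normal $\nu$.
\begin{enumerate}
\item $\kappa^\flat$ is bounded in $C^{k-1}$, $\gamma^\flat$ is bounded in $C^{k+1}$, and
$|\partial_s^{1+j}\kappa^\flat|+|\partial_s^{2+j}\gamma^\flat|\le C_jM^j$ for all $j$.
\item $\|\kappa^\sharp\|_{C^1}+\|\gamma^\sharp\|_{C^3}\le C\epsilon N^3$.
\item $\kappa^\sharp=\epsilon\{f+O(N^{-3/4})\}$ and $\gamma^\sharp=\epsilon N^{-2}\{f\nu+O(N^{-3/4})\}$.
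\end{enumerate}
\end{lemma}

\begin{proof}
Since $\gamma''=-\kappa\nu$, the function $\kappa$ is bounded in $H^k$ and $\gamma$ is bounded in $H^{k+2}$. Assertions~(1) and (2) follow from the inequalities of Sobolev and Bernstein, as $M^{2-k}\le\epsilon N^3$.

Let $l\le k+4$ be even. Comparing Fourier multipliers gives
$$\|(D/N)^{-l}g^\sharp\|\le N^{1/4}\|g\|,\qquad
\|(D/N)^{-l}g^\sharp-g\|\le CN^{1/4}\|(1-D^2/N^2)g\|\,.$$
As $\kappa^\sharp=\epsilon(D/N)^{-k-2}u^\sharp$, the first part of Assertion~(3) follows from (\ref{E2.b}). By the Leibniz rule and (\ref{E2.a}),
$$N^{-2}D^{k+4}\gamma=u\nu+O(N^{-1}),\qquad(1-D^2/N^2)(u\nu)=O(N^{-1})\,.$$
Taking $l=k+4$ gives the second part.
\end{proof}

\subsection{Test perturbations}

\begin{lemma}\label{L2.3}
Let $\kappa\in\M$ and let $\psi\in C^\infty(S^1)$ be real. There is an admissible sequence of order $k$ such that $\kappa_N\to\kappa$ in $C^{k-1}$, $\|\kappa_N^\flat-\kappa\|_\infty=O(\epsilon)$, and $\Psi=\psi+O(N^{-1})$. If $\psi=1$, then also $\E(\kappa_N)\to0$.
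\end{lemma}

\begin{proof}
The map $\kappa\mapsto(\vartheta(2\pi),\gamma(2\pi))\in\mathbb{R}\times\mathbb{C}$ is smooth on $C^0(S^1)$. Its derivative at $\kappa$ is $h\mapsto(\int h,-i\int h\gamma)$. This is onto, since $1$, $\re\gamma$ and $\operatorname{Im}\gamma$ are linearly independent. By the implicit function theorem, there are fixed smooth functions $h_1,h_2,h_3$ and numbers $c_i=O(\epsilon)$ such that
$$\kappa_N:=\kappa+\epsilon\psi\cos(Ns)+c_1h_1+c_2h_2+c_3h_3\in\M$$
for large $N$. The stated properties follow directly from this formula.
\end{proof}

\section{A criterion for generic determination}\label{S3}

This section reduces our results to a statement about the moments $\m_p$.

\begin{theorem}\label{T3.1}
Let $\sim$ be an equivalence relation on $\M$ with closed graph. Assume:
\begin{enumerate}
\item[(C1)] There is a family of invariants such that $\kappa\sim\tilde\kappa$ implies $\I_j(\kappa)=\I_j(\tilde\kappa)$ for all $j$.
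\item[(C2)] For each $p_0\ge2$ there is $k_0$ with the following property. If $\kappa_N\sim\tilde\kappa_N$ are admissible sequences of order $k\ge k_0$, then $\m_p(\kappa_N)-\m_p(\tilde\kappa_N)\to0$ for all even $p\le p_0$.
\end{enumerate}
Then for generic $\kappa$, the relation $\kappa\sim\tilde\kappa$ implies that $\tilde\kappa(s)=\kappa(s_0\pm s)$ for some $s_0$.
\end{theorem}

\subsection{Persistence of partners}
Call $\kappa$ \emph{stable} for $\sim$ if the following holds. Whenever $\kappa\sim\tilde\kappa\in\M_n$ and $U$ is a neighbourhood of $\tilde\kappa$, every element of some neighbourhood of $\kappa$ is equivalent to an element of $\M_n\cap U$.

\begin{lemma}\label{L3.2}
If $\sim$ has closed graph and satisfies {\rm(C1)}, then a generic $\kappa$ is stable.
\end{lemma}

\begin{proof}
Let $U$ range over a countable base of $\M$. Let $E_{n,U}$ be the set of elements equivalent to some element of $\M_n\cap\overline U$. Suppose that a sequence in $E_{n,U}$ converges. By Lemma~\ref{L2.1}~(1), the corresponding elements of $\M_n\cap\overline U$ have a subsequence which converges in $C^\infty$. Thus $E_{n,U}$ is closed, and its boundary is nowhere dense. Any $\kappa$ which lies on none of these boundaries is stable.
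\end{proof}

Every neighbourhood of $\kappa$ contains a $C^{k-1}$ ball once $k$ is large. Lemmas~\ref{L2.1} and~\ref{L2.3} therefore give the following.
\begin{quote}
$(*)$ Let $\kappa$ be stable, let $\kappa\sim\tilde\kappa$, and let $U$ be a neighbourhood of $\tilde\kappa$. For all large even $k$ and all $\psi$, the sequence $\kappa_N$ of Lemma~\ref{L2.3} has, for large $N$, partners $\tilde\kappa_N\sim\kappa_N$ which lie in $U$ and form an admissible sequence.
\end{quote}

\subsection{The distribution of the curvature}
Write $\kappa\approx\tilde\kappa$ if $\kappa\sim\tilde\kappa$ and if $\kappa^2$ and $\tilde\kappa^2$ have the same distribution with respect to $ds$. The relation $\approx$ also has closed graph and satisfies (C1).

\begin{lemma}\label{L3.3}
If $\kappa$ is stable for $\sim$ and $\kappa\sim\tilde\kappa$, then $\kappa\approx\tilde\kappa$.
\end{lemma}

\begin{proof}
Fix an even $p\ge2$ and a neighbourhood $U$ of $\tilde\kappa$. Apply $(*)$ with $\psi=1$ and with $k$ so large that (C2) holds for $p_0=p$. Then $\m_2(\kappa_N)-\m_2(\tilde\kappa_N)\to0$ and $\E(\kappa_N)\to0$. By Lemma~\ref{L2.1}~(3), $\E(\tilde\kappa_N)\to0$.

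By (\ref{E2.b}), the envelope of $\tilde\kappa_N$ satisfies $\|\tilde\Psi'\|\to0$. By (C2) for the moment $\m_0$, we have $\|\tilde\Psi\|^2\to2\pi$. Hence $|\tilde\Psi|\to1$ uniformly. Now (C2) for $\m_p$ gives $\int\tilde\kappa_N^p\to\int\kappa^p$. As $\tilde\kappa_N\in U$ and $U$ is arbitrary, $\int\tilde\kappa^p=\int\kappa^p$. These moments determine the distribution of $\kappa^2$.
\end{proof}

\subsection{The derivative of the curvature}
Put $y=\kappa^2$ and $\tilde y=\tilde\kappa^2$.

\begin{lemma}\label{L3.4}
Let $\kappa$ be stable for $\approx$, and let $\kappa\approx\tilde\kappa$. Suppose that $v=y(s_0)$ is a regular value of both $y$ and $\tilde y$, and that $y''(s_0)\ne0$. Then there is $\tilde s$ with $\tilde y(\tilde s)=v$ and $|\tilde y'(\tilde s)|=|y'(s_0)|$.
\end{lemma}

\begin{proof}
Suppose not, and put $\sigma=|y'(s_0)|$. Note that $v>0$, as $v$ is a regular value. There are $c>0$ and an interval $I$ around $v$ such that, on the set where $g^2\in I$:
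\begin{itemize}
\item $|(g^2)'|\ge c$ for all $g$ which are $C^1$ close to $\kappa$ or to $\tilde\kappa$;
\item $\big||(g^2)'|-\sigma\big|\ge c$ for all $g$ which are $C^1$ close to $\tilde\kappa$.
\end{itemize}
Choose $\chi\in C_0^\infty(I)$ with $\chi(v)=1$. Choose $\psi$ with $\psi(s_0)=1$, supported in an interval on which neither $y'$ nor $y''$ vanishes. Apply $(*)$ to $\approx$, with $U$ a small $C^1$ neighbourhood of $\tilde\kappa$. Put $\omega=N/\sigma$ and
$$\mathcal{O}(g):=\int_{S^1}\chi(g^2)e^{-i\omega g^2}ds\,.$$
This depends only on the distribution of $g^2$, so $\mathcal{O}(\kappa_N)=\mathcal{O}(\tilde\kappa_N)$.

Let $g$ be $\kappa_N^\flat$ or $\tilde\kappa_N^\flat$. By Lemma~\ref{L2.2}~(1), each integration by parts in $\mathcal{O}(g)$ gains a factor $M/N=N^{-\eta}$. Thus $\mathcal{O}(g)=O(N^{-\infty})$. Expand $\mathcal{O}$ about $g$ to first order. The remainder is $O(N^2\epsilon^2)$, so Lemma~\ref{L2.2}~(3) gives
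$$\mathcal{O}(\kappa_N)=-2i\omega\epsilon\int_{S^1}g\,\chi(g^2)\re(\Psi e^{iNs})e^{-i\omega g^2}ds+O(\epsilon N^{1/4})$$
with $g=\kappa_N^\flat$, and likewise for $\tilde\kappa_N$.

For $\tilde\kappa_N$, the phases $\pm Ns-\omega g^2$ have derivative of modulus at least $cN/\sigma$, and $\tilde\Psi$ is bounded in $H^1$. One integration by parts gives $\mathcal{O}(\tilde\kappa_N)=O(\epsilon N^{1/4})$.

For $\kappa_N$, Lemma~\ref{L2.3} lets us replace $g$ by $\kappa$ and $\Psi$ by $\psi$. One of the phases $\pm Ns-\omega y$ has a single critical point on the support of $\psi$, namely $s_0$, and it is non-degenerate. The other phase has none. Stationary phase gives $|\mathcal{O}(\kappa_N)|\ge c'\epsilon N^{1/2}$ with $c'>0$. This is a contradiction.
\end{proof}

\subsection{The proof of Theorem~\ref{T3.1}}
For generic $\kappa$:
\begin{enumerate}
\item[(G1)] no two of $y'$, $y''$, $y'''$ have a common zero;
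\item[(G2)] the map $\mathbf{j}y:=(y,(y')^2,y''):S^1\to\mathbb{R}^3$ is injective.
\end{enumerate}
Indeed, (G1) fails on a finite union of submanifolds of codimension two in the space of jets of plane curves. Where $\kappa=0$, these are given by $\kappa=\kappa'=0$ and by $\kappa=\kappa''=0$. Similarly, (G2) fails on a finite union of submanifolds of codimension three in the space of pairs of jets. Where $\kappa=0$, the conditions are $\kappa_1=\kappa_2=0$ and $\kappa_1'=\pm\kappa_2'$. So the multijet transversality theorem \cite[Theorem II.4.13]{GG} shows that (G1) and (G2) hold on a dense set. Together they make $\mathbf{j}y$ an embedding, and so they define an open set.

Let $\kappa$ satisfy (G1) and (G2) and be stable for both $\sim$ and $\approx$. Let $\kappa\sim\tilde\kappa$. By Lemma~\ref{L3.3}, $\kappa\approx\tilde\kappa$. In particular, $\tilde y$ has the same range as $y$ and is constant on no interval.

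Let $Y$ be the set of common regular values $v$ in this range such that, on $y^{-1}(v)$, the function $y''$ has no zero and the values of $|y'|$ are distinct. If two branches of $y$ had equal $|y'|$ over an interval of values, they would have equal $y''$, contrary to (G2). By this, (G1) and Sard's theorem, $Y$ is open and dense in the range. Hence $\tilde y^{-1}(Y)$ is dense in $S^1$.

For $v\in Y$, the densities of the two distributions agree:
$$\sum_{y(s)=v}|y'(s)|^{-1}=\sum_{\tilde y(s)=v}|\tilde y'(s)|^{-1}\,.$$
The terms on the left are distinct, and by Lemma~\ref{L3.4} each occurs on the right. So there are no other terms on the right. Over a small interval in $Y$, each branch of $\tilde y$ thus has the same $(y')^2$, as a function of $v$, as a branch of $y$. Differentiating in $v$ shows that it also has the same $y''$. By density, $\mathbf{j}\tilde y(S^1)\subset\mathbf{j}y(S^1)$.

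The map $F:=(\mathbf{j}y)^{-1}\circ\mathbf{j}\tilde y$ is smooth, because $\mathbf{j}y$ is an embedding. We have $\tilde y=y\circ F$ and $(\tilde y')^2=(y')^2\circ F$. Hence $(F')^2=1$ on a dense set, and $F(s)=s_0\pm s$. The zeros of $\kappa$ are simple by (G1), and $\tilde\kappa$ is smooth, so $\tilde\kappa=\pm\kappa\circ F$ with a single sign. Both functions have integral $2\pi$, so the sign is positive.\qed

\section{The proof of Theorem~\ref{T1.2}~(1) -- heat flow into the plane}\label{S4}

Section~\ref{S4.1} sets up the verification of (C2); it is used again in Section~\ref{S5}. Sections~\ref{S4.2} and~\ref{S4.3} verify (C1) and (C2) for the relation $\beta_{\Omega_\kappa}=\beta_{\Omega_{\tilde\kappa}}$. This relation clearly has closed graph, so Theorem~\ref{T1.2}~(1) then follows from Theorem~\ref{T3.1}.

\subsection{Extracting the moments}\label{S4.1}
Fix $p_0\ge2$ and an admissible sequence of order $k\ge30$. For $b=1,\dots,p_0+1$ define $\zeta$ and a length $T$ by
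$$\zeta:=bN^{-1/(4p_0+4)},\qquad NT^3=\zeta^2\,.$$
For large $N$ we have $N^{-2/5}\le T\le N^{-1/3-1/(7p_0+7)}$ and $N^{-1/4}\le\zeta^{p_0+1}$.

We shall construct a number $\Z(\Omega)$, depending on $N$ and $T$ and determined by the data, such that
\begin{equation}\label{E4.a}
\Z(\Omega_{\kappa_N})=\Theta\Big\{\sum_{p=0}^{p_0}c_p\m_p(\kappa_N)\zeta^p+O(\zeta^{p_0+1})\Big\}\,.
\end{equation}
Here $\Theta=\Theta(N,T)\ne0$ and the constants $c_p$ do not depend on the sequence, and $c_p\ne0$ for even $p$. This implies (C2). Indeed, subtract the formulae for two equivalent sequences and invert the Vandermonde matrix $(b^p)$. This gives
$$c_p\{\m_p(\kappa_N)-\m_p(\tilde\kappa_N)\}=O(\zeta^{p_0+1-p})\to0\,.$$

Let $\Omega_\tau$ be the domain bounded by $\gamma_\tau:=\gamma^\flat+\tau\gamma^\sharp$, for $0\le\tau\le1$, so that $\Omega_1=\Omega_{\kappa_N}$. These curves satisfy a uniform chord-arc bound. Let $V$ be the outward normal velocity at $\tau=0$. By Lemma~\ref{L2.2},
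\begin{equation}\label{E4.b}
V=\epsilon N^{-2}\{f+O(N^{-3/4})\},\qquad\|V\|_{C^3}\le C\epsilon N^3\,.
\end{equation}
The arclength and curvature of $\gamma_0$ differ from $s$ and $\kappa$ by $O(\epsilon N^3)$. Even after multiplication by $N$, this is far below the errors kept in Lemma~\ref{L4.1}, so we use the same letters for them. Write $r=s-\tilde s\in(-\pi,\pi]$ and $R=|\gamma_0(s)-\gamma_0(\tilde s)|$.

\begin{lemma}\label{L4.1}
Let $a\ge1$.
\begin{enumerate}
\item If $|H(s,\tilde s)|\le C|r|^ae^{-c|r|/T}$, then $\iint V(s)V(\tilde s)H\,dsd\tilde s=O(\epsilon^2N^{-4}T^{a+1})$.
\item If $H=\kappa(s)^p|r|^ae^{-(1/T+iN)|r|}$, then
$$\iint V(s)V(\tilde s)H\,dsd\tilde s=\tfrac12\Gamma(a+1)\epsilon^2N^{-4}T^{a+1}\{\m_p+O(N^{-1/4})\}\,.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion~(1) follows from (\ref{E4.b}) and the Cauchy--Schwarz inequality. As $\Psi$ is bounded in $H^1$, we have $\|\Psi-\Psi(\cdot-r)\|\le C|r|$, and the terms containing $e^{\pm2iNs}$ integrate to $O(N^{-1})$. Thus
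$$\int V(s)V(s-r)\kappa(s)^pds=\epsilon^2N^{-4}\{\tfrac12\m_p\cos(Nr)+O(|r|+N^{-3/4})\}\,.$$
Now use $2e^{-iN|r|}\cos(Nr)=1+e^{-2iN|r|}$ and integrate in $r$.
\end{proof}

\subsection{The invariants}\label{S4.2}
By the divergence theorem, for $\Omega=\Omega_\kappa$,
$$-4\pi t\,\beta_\Omega'(t)=\iint e^{-|\gamma(s)-\gamma(\tilde s)|^2/(4t)}\cos(\vartheta(s)-\vartheta(\tilde s))\,dsd\tilde s\,.$$
Here $|\gamma(s)-\gamma(\tilde s)|^2$ is the integral of $\cos(\vartheta(s_1)-\vartheta(s_2))$ over $[\tilde s,s]^2$. Laplace's method gives
$$-(4\pi t)^{1/2}\beta_\Omega'(t)\sim2\pi+\sum_{j\ge0}t^{j+1}\int_{S^1}P_j\,ds,$$
where $P_j$ is a universal polynomial of weight $2j+2$ which is even in $\kappa$.

To find the quadratic part, expand both cosines to second order and use Parseval's identity. The mode $m$ of $\kappa$ contributes $2\pi|\hat\kappa(m)|^2m^{-2}F(tm^2)$, where
$$F(x)=e^{-x}-\frac12-\frac{1-e^{-x}}{2x}=\sum_{j\ge0}\frac{(-1)^{j+1}(2j+3)}{2(j+2)!}x^{j+1}\,.$$
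None of these coefficients vanishes. This proves (C1).

\subsection{The moments}\label{S4.3}
Let $\mu=T^{-1}+iN$, let $q$ be a large integer, and let $g(x)=|x|^qe^{-\mu|x|}$. By uniqueness for the Laplace transform, $\beta_\Omega$ determines
$$\Z(\Omega):=\int_\Omega\int_\Omega(\Delta g)(x-\tilde x)\,dxd\tilde x
=-\oint\!\!\oint g(x-\tilde x)\,\nu(x)\cdot\nu(\tilde x)\,.$$
Let $w_\tau=\Delta g*\mathbf{1}_{\Omega_\tau}$. At $\tau=0$,
$$\partial_\tau\Z=2\oint Vw_0,\qquad
\partial_\tau^2\Z=2\oint\!\!\oint V(s)V(\tilde s)\Delta g+\oint(W_0w_0+W_1\cdot\nabla w_0),$$
where $W_0$ and $W_1$ are bounded. From the boundary form of $\Z$ and Lemma~\ref{L2.2}~(2), $\partial_\tau^3\Z=O(\epsilon^3N^{12}T^q)$ for $0\le\tau\le1$.

By the divergence theorem, the boundary values of $w_0$ and $\nabla w_0$, and the inner integral in $\Z(\Omega_0)$, are finite sums of integrals
$$\int\mu^aR^{q-a'}e^{-\mu R}B(s,r)\,dr,\qquad0\le a,a'\le2\,.$$
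For small $r\ne0$ we have $|\partial_rR|\ge\frac12$ and $|\partial_r^jB|+|\partial_r^{j+1}R|\le C_jM^j$. The other values of $r$ contribute $O(e^{-c/T})$. Integrate by parts $q-3$ times on each side of $r=0$. There are no boundary terms, and $MT\ge1$, so each integral is $O(N^3T^qN^{-\eta(q-3)})$. For $q$ large, Taylor's formula therefore gives
$$\Z(\Omega_1)=\oint\!\!\oint V(s)V(\tilde s)\Delta g+O(\epsilon^2N^{-4}T^q)\,.$$

Finally, $R=|r|-\kappa(s)^2|r|^3/24+O(r^4)$, and the leading part of $\Delta g$ is $\mu^2g$. Thus
$$\Delta g=\mu^2|r|^qe^{-\mu|r|}\sum_{2p\le p_0}\frac1{p!}\Big(\frac{\mu\kappa(s)^2|r|^3}{24}\Big)^p
+O\big(N^2T^{q-1}|r|e^{-c|r|/T}\zeta^{p_0+1}\big)\,.$$
Since $\mu T^3=i\zeta^2(1+O(N^{-1/2}))$, Lemma~\ref{L4.1} gives (\ref{E4.a}) with $\Theta=\mu^2\epsilon^2N^{-4}T^{q+1}$. This proves (C2).\qed

\section{The Dirichlet-to-Neumann map and the heat trace}\label{S5}

We now verify (C2) for the Dirichlet spectrum. For $\re\mu>0$ put $z=\mu^2$ and $\R=(-\Delta+z)^{-1}$, with Dirichlet boundary conditions. Let $\Lambda=\Lambda(z)$ send a function on $\partial\Omega$ to the outward normal derivative of its extension $v$ with $\Delta v=zv$.

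Section~\ref{S5.1} expresses the variations of $\Tr\R^q$ through $\Lambda$. Section~\ref{S5.2} shows that all terms but one are negligible. Section~\ref{S5.3} expands $\Lambda$, and Section~\ref{S5.4} evaluates the remaining term.

\subsection{Variational formulae}\label{S5.1}
Green's formula gives the eigenfunction expansion of $v$. It shows that for $q\ge3$ the operator $\partial_z^q\Lambda$ has the kernel
\begin{equation}\label{E5.a}
(-1)^{q-1}q!\sum_j\partial_\nu\phi_j(s)\,\partial_\nu\phi_j(\tilde s)(\lambda_j+z)^{-q-1}\,.
\end{equation}

\begin{lemma}\label{L5.1}
Let $\gamma_\tau$ be a family of smooth embeddings, affine in $\tau$, with normal velocity $V$ and tangential velocity $U$. Let $q\ge3$, let $C_q=(-1)^{q-1}/(q-1)!$, and let $W=\partial_\tau V-\kappa V^2-U\partial_sV$. Then:
\begin{enumerate}
\item $\partial_\tau\Tr\R^q=C_q\Tr(V\partial_z^q\Lambda)$.
\item $\partial_\tau^2\Tr\R^q=C_q\Tr(W\partial_z^q\Lambda)-C_q\Tr\partial_z^q(V\Lambda V\Lambda)$.
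\end{enumerate}
\end{lemma}

\begin{proof}
Assertion~(1) follows from (\ref{E5.a}) and Hadamard's formula $\partial_\tau\lambda_j=-\oint V(\partial_\nu\phi_j)^2$, applied to analytic branches of the eigenvalues.

Regard $\Lambda$ as acting on the parameter circle, and fix boundary data $h$ there. Then $\partial_\tau v$ has boundary values $-V\Lambda h-U\partial_sh$. On the boundary, $\partial_\nu^2v=zh-\partial_s^2h-\kappa\Lambda h$. The normal $\nu$ changes at the rate $\kappa U-\partial_sV$ in the tangential direction. Differentiating $\Lambda h=\nu\cdot\nabla v$ therefore gives
$$\partial_\tau\Lambda=-\Lambda V\Lambda-\kappa V\Lambda+[U\partial_s,\Lambda]+zV-\partial_sV\partial_s\,.$$
The last two terms are annihilated by $\partial_z^q$. Since $\partial_z^j\Lambda$ is a pseudo-differential operator of order $1-2j$, the other terms become trace class. Differentiate Assertion~(1) and use the cyclicity of the trace to obtain Assertion~(2).
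\end{proof}

\subsection{The slow part is invisible}\label{S5.2}
Adopt the notation of Section~\ref{S4.1}, and take
\begin{equation}\label{E5.b}
\mu=\tfrac12(T^{-1}+iN)\,.
\end{equation}
Then $\operatorname{Im}z=N/(2T)$. Hence $\R$ has norm $O(T/N)$ on $L^2$, norm $O(T)$ from $L^2$ to $H_0^1$, and norm $O(NT)$ from $H^{-1}$ to $H_0^1$.

\begin{lemma}\label{L5.2}
Let $A>0$. For all sufficiently large $q$, the eigenfunctions of $\Omega_0$ satisfy, uniformly in $s$,
$$\sum_j(\partial_\nu\phi_j(s))^2(\lambda_j+z)^{-q-1}=O\big(N^{-A}(T/N)^q\big)\,.$$
\end{lemma}

\begin{proof}
Move the boundary point to the origin. In a disc of fixed radius, $\Omega_0$ is then given by $x_2>h(x_1)$, where $h(0)=h'(0)=0$ and $|h^{(2+j)}|\le C_jM^j$. Put $\ell=TN^{\eta/2}$. Multiply $h$ by a cut-off function at scale $\ell$ to obtain $\tilde h$, and let $\tilde\Omega=\{x_2>\tilde h(x_1)\}$. Since $\ell M\ge1$,
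\begin{equation}\label{E5.c}
|\tilde h'|\le C\ell,\qquad|(x_1\partial_{x_1})^j\tilde h'|\le C_j\ell(\ell M)^{j-1}\quad(j\ge1)\,.
\end{equation}
In the area-preserving coordinates $(x_1,x_2-\tilde h(x_1))$, the set $\tilde\Omega$ is the half plane. The operator $-\Delta$ becomes $P=-\nabla\cdot a\nabla$, where the matrix $a$ is a polynomial in $\tilde h'$.

Let $g_1$ be real, smooth and compactly supported in the open half plane, with $\int x_2g_1=1$. Put $\delta=N^{-A-10}$ and $g=\delta^{-3}g_1(\cdot/\delta)$. Elliptic regularity gives $\|\phi_j\|_{C^2}\le C\lambda_j^2$, so
$$\int g\phi_j=-\partial_\nu\phi_j(0)+O(\delta\lambda_j^2)\,.$$
Also $\lambda_j\ge cj$, so $\sum_j\lambda_j^4|\lambda_j+z|^{-q-1}=O(N^{10}(T/N)^q)$ for $q\ge6$. It therefore suffices to prove the stated bound for $\partial_z^q\int g\R g$.

We may replace $\Omega_0$ by $\tilde\Omega$. To see this, conjugate the resolvents by $e^{c|x|/T}$ with $c$ small. This is the Combes--Thomas argument, and it shows that $\R g$ and its gradient are $O(\delta^{-2}e^{-c'\ell/T})$ in $L^2$ outside the disc of radius $\ell/2$, for both sets. So the two values of $\int g\R g$ differ by $O(N^{-\infty})$. This holds on a disc of radius $cN/T$ about $z$, and Cauchy's estimate handles the derivatives.

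Let $G(z)=\int g(P+z)^{-1}g$. For real $\theta$, a dilation gives
$$G(e^{2\theta}z)=e^{-2\theta}\int g_\theta(P_\theta+z)^{-1}g_\theta,$$
where $g_\theta=e^{-\theta}g(e^{-\theta}\cdot)$ and $P_\theta$ has the coefficients $a(e^{-\theta}\cdot)$. Each $\theta$-derivative of $g_\theta$ at $\theta=0$ is $O(\delta^{-2})$ in $L^2$. By (\ref{E5.c}), $\partial_\theta^jP_\theta:H_0^1\to H^{-1}$ has norm $O(\ell(\ell M)^{j-1})$. Multiplication by a resolvent turns this into $O((\ell M)^j)$, because $NT\le M$. Hence $(z\partial_z)^jG=O(\delta^{-4}N(\ell M)^j)$ for every $j$. It follows that
$$\partial_z^qG=O\big(\delta^{-4}N(\ell M/N^2)^q\big)=O\big(\delta^{-4}N^{1-\eta q/2}(T/N)^q\big)\,.$$
As $\delta$ does not depend on $q$, this proves the lemma.
\end{proof}

\subsection{The pseudo-differential calculus near glancing}\label{S5.3}
Let $\rho=(\xi^2+\mu^2)^{1/2}$ with $\re\rho>0$. For an integer $c$, the inverse Fourier transform of $\rho^{-c}$ at $r\ne0$ is
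\begin{equation}\label{E5.d}
\frac{(|r|/2\mu)^{(c-1)/2}K_{(c-1)/2}(\mu|r|)}{\sqrt\pi\,\Gamma(c/2)}
=\frac{|r|^{c/2-1}e^{-\mu|r|}}{\Gamma(c/2)(2\mu)^{c/2}}\Big(1+O\Big(\frac1{|\mu r|}\Big)\Big)\,.
\end{equation}
The asymptotic form holds for $|\mu r|\ge1$, and it may be differentiated in $r$. Periodizing such kernels over the boundary changes them only by $O(e^{-c'/T})$, which we ignore.

A \emph{term of order $l$} is an operator on the boundary with left symbol
$$J(s)\,\xi^a\rho^{\,l-w-a},\qquad0\le a\le w+e,$$
where $J$ is a constant multiple of a monomial in $\kappa,\kappa',\dots$ of degree $e$ and weight $w$.

\begin{lemma}\label{L5.3}
There is a universal formal sum of terms of order $1$, with finitely many of each weight, which has the following properties.
\begin{enumerate}
\item Let $\alpha,A>0$. For all large $w_0$ there is $k_0$ such that the sum $\tilde\Lambda$ of the terms of weight less than $w_0$ satisfies
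$$\|\Lambda-\tilde\Lambda\|_{H^{-3}\to H^3}\le CN^{-A}$$
whenever $N/4\le|\mu|\le N$, $\re\mu\ge1/(4T)$, and $N^{-1}\le T\le N^{-1/3-\alpha}$. The constant is uniform over curves bounded in $C^{k_0}$ with a uniform chord-arc bound.
\item The term with $w=e=p$ and $a=2p$ is $b_p\kappa^p\xi^{2p}\rho^{1-3p}$, where $b_0=1$ and $(-1)^{p-1}b_p>0$ for $p\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\zeta=(NT^3)^{1/2}\le N^{-3\alpha/2}$. Call a remainder \emph{small} if its norm from $H^{-4}$ to $H^4$ can be made smaller than any given power of $N$ by keeping enough terms and taking $k_0$ large. This norm is controlled by the $C^8$ norm of the kernel.

Let $\Xi=|\xi|+N$. Since $\rho^2=(\mu+i\xi)(\mu-i\xi)$, we have $c\,\Xi(NT)^{-1/2}\le|\rho|\le C\Xi$. So for $|l|\le1$ a term of order $l$ has symbol $O(\Xi^{l-w}(NT)^{(3w+1)/2})$. Its norm from $H^{-4}$ to $H^4$ is $O(N^{10}\zeta^w)$ if $w\ge9$. Thus terms of large weight are small. Similarly, terms of order $1$ have norm $O(N)$ from $H^\sigma$ to $H^{\sigma-1}$ for $|\sigma|\le3$.

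Next consider the composition of two terms, and expand the second coefficient $J$ by Taylor's formula. This gives the usual series in $\partial_\xi^j(\cdot)D^j(\cdot)$. The derivative $\partial_\xi$ raises $a$ by at most one, and $D$ raises $w$ by one. So the series consists of terms whose order is the sum of the two orders. The remainder is small, since each $\partial_\xi$ gains a factor $\Xi/|\rho|^2\le CTN/\Xi$.

Let $G(x)=(2\pi)^{-1}K_0(\mu\sqrt x)$. The single and double layer operators $\mathcal{S}$ and $\mathcal{D}$ have the kernels
$$G(R^2)\qquad\text{and}\qquad2G'(R^2)\,(\gamma(\tilde s)-\gamma(s))\cdot\nu(\tilde s),$$
where $R=|\gamma(s)-\gamma(\tilde s)|$. Green's formula gives
\begin{equation}\label{E5.e}
\mathcal{S}\Lambda=\tfrac12+\mathcal{D}\,.
\end{equation}
By the chord-arc bound, only small $r$ matters. Write $R^2=r^2(1-\omega)$. The Taylor series of $\omega$ in $r$ consists of monomials $J(s)r^w$ with $e\ge2$. That of $(\gamma(\tilde s)-\gamma(s))\cdot\nu(\tilde s)$ consists of monomials $J(s)r^{w+1}$ with $e\ge1$.

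Expand $G(R^2)$ and $G'(R^2)$ in powers of $\omega$. The function $r^{2j}G^{(j)}(r^2)$ is a multiple of $(\mu|r|)^jK_j(\mu|r|)$. For $j\ge1$ it is $O((1+N|r|)^je^{-c|r|/T})$, and $\omega=O(r^2)$. So the $j$-th Taylor remainder is $O(N^C\zeta^{2j})$ in $C^8$ for large $j$, with $C$ independent of $j$. It is therefore small. The remainders from expanding the coefficients in $r$ are small too.

By (\ref{E5.d}), the Fourier transform of $r^{2j}G^{(j)}(r^2)$ is a multiple of $\mu^{2j}\rho^{-2j-1}$. Hence the symbols which occur are
\begin{align*}
&J\,\partial_\xi^w(\mu^{2j}\rho^{-2j-1})\text{ with }e\ge2j&&\text{for }\mathcal{S},\\
&J\,\partial_\xi^{w-1}(\mu^{2j+2}\rho^{-2j-3})\text{ with }e\ge2j+1&&\text{for }\mathcal{D}\,.
\end{align*}
Substitute $\mu^2=\rho^2-\xi^2$. Up to small remainders, $\mathcal{S}$ is then a sum of terms of order $-1$ whose part of weight $0$ is $1/(2\rho)$, and $\mathcal{D}$ is a sum of terms of order $0$.

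We can therefore solve (\ref{E5.e}) formally, by induction on the weight, with terms of order $1$. For $w_0$ large, $\mathcal{S}(\Lambda-\tilde\Lambda):H^{-3}\to H^4$ has norm smaller than any given power of $N$. By the jump relations, $\mathcal{S}^{-1}$ is the sum of the interior and exterior Dirichlet-to-Neumann maps. The distance from $-z$ to $[0,\infty)$ is bounded below, so elliptic regularity bounds $\mathcal{S}^{-1}:H^4\to H^3$ by a fixed power of $N$. This proves Assertion~(1).

For the unit disc, $\Lambda e^{i\xi s}=L(\xi)e^{i\xi s}$ with $L(\xi)=\mu I_\xi'(\mu)/I_\xi(\mu)$ and $\xi\in\mathbb{Z}$. The recurrence relations for the Bessel functions give
$$(L(\xi+1)+\xi+1)(L(\xi)-\xi)=\mu^2\,.$$
Apply Assertion~(1) with $\mu=N$ real. Then $L\sim\sum_pL_p$, where $\kappa^pL_p$ collects the terms with $w=e=p$. Each $L_p$ is a Laurent polynomial in $\rho$, homogeneous of degree $1-p$ in $(\xi,\rho)$, with most singular part $b_p\xi^{2p}\rho^{1-3p}$. Also $L_0=\rho$.

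Insert this in the recurrence, expand $L(\xi+1)$ about $\xi$, and take the part of degree $2-p$. The power $\rho^{2-3p}$ occurs only in $\sum_{i+j=p}L_iL_j-\xi\partial_\xi L_{p-1}$. Therefore
$$\sum_{i+j=p}b_ib_j=(4-3p)b_{p-1}\qquad(p\ge1)\,.$$
So $b_1=\frac12$. For $p\ge2$, the numbers $B_p=(-1)^{p-1}b_p$ satisfy
$$2B_p=(3p-4)B_{p-1}+\sum_{i=1}^{p-1}B_iB_{p-i},$$
and hence are positive. (This is the familiar recursion for the logarithmic derivative of the Airy function.)
\end{proof}

\subsection{The proof of Theorem~\ref{T1.1}}\label{S5.4}
By Theorem~\ref{T1.4}~(1), a domain isospectral to $\Omega_\kappa$ is simply connected and has perimeter $2\pi$. So it is congruent to some $\Omega_{\tilde\kappa}$. Isospectrality has closed graph, as the eigenvalues are continuous on $\M$. It satisfies (C1) by Theorem~\ref{T1.4}~(2). By Theorem~\ref{T3.1} and Section~\ref{S4.1}, it remains to establish (\ref{E4.a}).

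Given $p_0$, apply Lemma~\ref{L5.3} with $\alpha=1/(7p_0+7)$, $A=12$, and $w_0>p_0$. Let $k\ge\max(k_0,30)$, so that the lemma applies to $\Omega_0$. The integer $q$ is chosen last. With $\mu$ as in (\ref{E5.b}), define the spectral invariant
$$\Z(\Omega):=\Tr\R^q-z^{-1}\Tr\R^{q-1}=-z^{-1}\sum_j\lambda_j(\lambda_j+z)^{-q}\,.$$
Call a quantity \emph{negligible} if it is $O(\epsilon^2N^{-3}(T/N)^q)$. For the domain $\Omega_0$, put $\mathcal{Q}_q:=\Tr\partial_z^q(V\Lambda V\Lambda)$.

\smallskip\noindent\emph{Step 1: reduction to $\mathcal{Q}_q$.}
Extend $\gamma^\sharp$ to a vector field $X$ on $\Omega_0$ with $\|X\|_{C^1}\le C\epsilon N^3$. Pull the eigenvalue problem on $\Omega_\tau$ back by $\operatorname{id}+\tau X$. The coefficients of the resulting quadratic forms are rational in $\tau$. For complex $|\tau|\le\epsilon^{-1}N^{-5}$ they differ from their values at $\tau=0$ by $O(N^{-2})$. So $\R$ is holomorphic on this disc and obeys the bounds stated after (\ref{E5.b}).

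The inclusion $H_0^1(\Omega_0)\to L^2(\Omega_0)$ is bounded in the Schatten class $S_3$. Hence $\Tr\R^q=O(N^3(T/N)^q)$ on the disc. Cauchy's estimate gives $\partial_\tau^3\Z=O(\epsilon^3N^{18}(T/N)^q)$ on $[0,1]$, which is negligible.

Rellich's identity $2\lambda_j=\oint(x\cdot\nu)(\partial_\nu\phi_j)^2$ and Lemma~\ref{L5.2} show that $\Z(\Omega_0)$ is negligible when $q$ is large. By (\ref{E5.a}) and the same lemma, so are the terms containing $\Tr(V\partial_z^q\Lambda)$ and $\Tr(W\partial_z^q\Lambda)$ in Lemma~\ref{L5.1}, and their analogues for $q-1$. By Taylor's formula,
\begin{equation}\label{E5.f}
\Z(\Omega_1)=-\tfrac12C_q\mathcal{Q}_q+\tfrac12C_{q-1}z^{-1}\mathcal{Q}_{q-1}+\text{negligible}\,.
\end{equation}

\smallskip\noindent\emph{Step 2: replacing $\Lambda$ by $\tilde\Lambda$.}
By Lemma~\ref{L5.3} and (\ref{E4.b}), the operator $V\Lambda V\Lambda-V\tilde\Lambda V\tilde\Lambda$ maps $L^2$ to $H^2$ with norm $O(\epsilon^2N^{-5})$. This bounds its trace norm, on a disc of radius $cN/T$ about $z$. By Cauchy's estimate, up to a negligible error,
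\begin{equation}\label{E5.g}
\mathcal{Q}_q=\iint V(s)V(\tilde s)\,\partial_z^q\{\tilde\Lambda(s,\tilde s)\tilde\Lambda(\tilde s,s)\}\,dsd\tilde s\,.
\end{equation}
Split this integral with a smooth cut-off in $r$ at the scale $r_0=N^{-1/2}$.

\smallskip\noindent\emph{Step 3: the region $|r|\le2r_0$.}
Consider a term with symbol $J\xi^a\rho^{-c}$, so that $c=a+w-1\le3w-1$. Its $j$-th derivative in $z$ is a multiple of $J\xi^a\rho^{-c-2j}$. If $j\ge4$, the kernel of this derivative is $C^2$. By homogeneity and (\ref{E5.d}), its $C^2$ norm on $|r|\le2r_0$ is
$$O\big(N^{C-w-2j}(Nr_0)^{c/2+j}\big)=O\big(N^C(r_0/N)^j\big)\,.$$
If $j\le3$, the kernel is a distribution in $r$ of order two and of size $O(N^C)$. For $q\ge8$, each product arising from the Leibniz rule has a factor of the first kind. So this region contributes $O(\epsilon^2N^C(r_0/N)^q)$, with $C$ independent of $q$. Since $r_0/T\le N^{-1/10}$, this is negligible for large $q$.

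\smallskip\noindent\emph{Step 4: the region $|r|\ge r_0$.}
By (\ref{E5.d}), the kernel of a term of order $1$ is bounded by a constant times
$$N^{1/2}|r|^{-3/2}|e^{-\mu|r|}|\cdot(N|r|)^{(a-w-e)/2}\,|r|^{w-e}\,(N|r|^3)^{e/2}\,.$$
A term with $a<w+e$ thus gains the factor $(N|r|)^{-1/2}\le N^{-1/4}$, and a term with $w>e$ gains the factor $|r|$. The other terms are those of Lemma~\ref{L5.3}~(2). With $x=\kappa(s)\mu^{1/2}|r|^{3/2}$ we obtain
$$\tilde\Lambda(s,\tilde s)=-(2\mu)^{1/2}|r|^{-3/2}e^{-\mu|r|}\Big\{\sum_{p\le p_0}e_px^p+O\big(\zeta^{p_0+1}(1+|r|/T)^C\big)\Big\},$$
where
$$e_p:=\frac{(-1)^{p-1}b_p}{2^{3p/2}\,\Gamma((3p-1)/2)}\,.$$
Every $e_p$ is positive; for $p=0$ this is because $\Gamma(-\frac12)<0$. The same formula holds for $\tilde\Lambda(\tilde s,s)$, since $\kappa(\tilde s)=\kappa(s)+O(|r|)$. By (\ref{E5.d}), the formula for $\partial_z^j\tilde\Lambda$ is obtained on multiplying by $(-|r|/2\mu)^j$.

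Define $d_p$ by $\sum d_px^p=(\sum e_px^p)^2$. Then every $d_p$ is positive, and the kernel in (\ref{E5.g}) equals
$$2(-1)^q\mu^{1-q}|r|^{q-3}e^{-(1/T+iN)|r|}\Big\{\sum_{p\le p_0}d_px^p+O\big(\zeta^{p_0+1}(1+|r|/T)^C\big)\Big\}\,.$$
The cut-off may be removed from this expression with a negligible error. We have $\mu T^3=\frac i2\zeta^2(1+O(N^{-1/2}))$, so Lemma~\ref{L4.1} gives
$$\mathcal{Q}_q=\Theta_q\Big\{\sum_{p\le p_0}d_p\,\Gamma\big(q-2+\tfrac{3p}2\big)\big(\tfrac i2\big)^{p/2}\m_p\zeta^p+O(\zeta^{p_0+1})\Big\},$$
where $\Theta_q:=(-1)^q\mu^{1-q}\epsilon^2N^{-4}T^{q-2}$. Here we used that negligible quantities are $O(T^2|\Theta_q|)$.

The same computation for $q-1$ shows that $z^{-1}\mathcal{Q}_{q-1}=O(|\Theta_q|/(NT))$. So (\ref{E5.f}) gives (\ref{E4.a}), with every $c_p$ non-zero. This completes the proof of Theorem~\ref{T1.1}.\qed

\section{Heat content with Dirichlet boundary conditions}\label{S6}

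The function $Q_\Omega$ sees only those eigenvalues which have an eigenfunction of non-zero mean. The next lemma shows that generically it sees them all. We include a proof for completeness.

\begin{lemma}\label{L6.1}
For generic $\kappa$, every eigenvalue of $\Omega_\kappa$ is simple and $\int\phi_j\ne0$ for all $j$.
\end{lemma}

\begin{proof}
For each $j$, the eigenvalue $\lambda_j$ is simple on a dense open set \cite{Mi,U}. Within this set, the condition $\int\phi_j\ne0$ is open. Suppose that $\int\phi_j=0$ on a non-empty open subset, and choose a domain in that subset whose boundary is not real analytic.

Since $\int\phi_j=0$, there is a smooth $w$ orthogonal to $\phi_j$ with $(-\Delta-\lambda_j)w=1$ in $\Omega$ and $w=0$ on $\partial\Omega$. Under a variation with normal velocity $V$, the derivative $\dot\phi_j$ solves $(-\Delta-\lambda_j)\dot\phi_j=\dot\lambda_j\phi_j$, with boundary values $-V\partial_\nu\phi_j$. The vanishing of the mean is invariant under scaling, so every $V$ is allowed. Green's formula gives
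$$0=\int_\Omega\dot\phi_j=\oint V\,\partial_\nu\phi_j\,\partial_\nu w\,.$$
By unique continuation, $\partial_\nu\phi_j$ vanishes on no arc. Hence $\partial_\nu w=0$.

So $w$ has zero Cauchy data on a smooth boundary and solves an analytic elliptic equation which the zero function does not solve. By the theorem of Kinderlehrer and Nirenberg \cite{KN}, the boundary is then real analytic. This is a contradiction.
\end{proof}

\subsection{The proof of Theorem~\ref{T1.2}~(2)}
Let $\kappa$ satisfy the conclusions of Theorem~\ref{T1.1} and Lemma~\ref{L6.1}, and let $Q_\Omega=Q_{\Omega_\kappa}$. By uniqueness of Dirichlet series, every eigenvalue of $\Omega_\kappa$ is an eigenvalue of $\Omega$. These eigenvalues are simple for $\Omega_\kappa$. So $Z_\Omega(t)-Z_{\Omega_\kappa}(t)$ is the sum of $e^{-t\lambda}$ over the remaining eigenvalues of $\Omega$, counted with multiplicity.

By Theorem~\ref{T1.4}~(1), the two domains have the same area, perimeter and Euler characteristic, and so this sum tends to $0$ as $t\downarrow0$. Hence there are no remaining eigenvalues, and Theorem~\ref{T1.1} applies.\qed

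\end{document}
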